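\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathrm U}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\dv}{\mathrm d}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\title{Local spectral statistics for sums of unitarily invariant Hermitian random matrices, from the bulk into the heavy tail}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalues of $A+UBU^\dagger$, where $A$ and $B$ are Hermitian and $U$ is Haar unitary. We prove that their correlation functions are close to those of the sine process at every non-degenerate energy where a dimensionless conductance, computed from the free convolution, is large. The estimate is uniform in the dimension and in both matrices. It requires no bound on norms or moments and no local regularity of the two spectra. As consequences we obtain bulk universality under weak convergence of the spectra alone, and bulk universality for all invariant stable ensembles with a non-trivial limiting level density, whatever their spectral measure. For the matrix models of the free $\alpha$-stable laws we also determine the statistics along the heavy tail. They are given by the sine process for $E\ll N^{1/(2\alpha)}$, by the Poisson process for $N^{1/(2\alpha)}\ll E\ll N^{1/\alpha}$, and by the Rosenzweig--Porter crossover at the critical scale.
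\end{abstract}

\section{Introduction}

\subsection{Introductory Remarks}

Kieburg and Zhang~\cite{KZ} classified the unitarily invariant ensembles on $\Herm(N)$ that are stable under addition, together with their domains of attraction, at fixed dimension $N$. Such an ensemble is described by a stability exponent $\alpha$, a scalar shift and an invariant spectral measure. Their motivation came from large $N$. Simulations and a supersymmetry calculation by Kieburg and Monteleone~\cite{KM} indicate that sums of heavy-tailed invariant matrices have sine-kernel statistics in the bulk but lose their level repulsion in the tail, although the eigenvectors are Haar distributed throughout. The local statistics of the stable ensembles, their universality and the cause of this transition are left open in~\cite{KZ}.

Conditionally on the spectra of its two terms, a sum of independent invariant matrices has the eigenvalues of
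\begin{equation}\label{model}
H=A+UBU^\dagger,
\end{equation}
with $U$ Haar distributed on $\U(N)$. The limiting level density of $H$ is a free convolution~\cite{V}. For bounded matrices the local law is due to Bao, Erd\H os and Schnelli~\cite{BES}, and edge statistics were obtained by Ahn~\cite{Ahn}.

The closest earlier result is the bulk universality theorem of Che and Landon~\cite{CL}. It also covers the orthogonal group and gives a rate. It assumes that $A$ and $B$ are bounded, that one spectrum converges at a polynomial rate, and that every eigenvalue of the other lies within $N^{-1+o(1)}$ of the corresponding quantile of a regular density. These assumptions exclude heavy-tailed ensembles. They also exclude bounded pairs such as two matrices with three distinct eigenvalues each. A newer route to universality goes through loop equations~\cite{BH} and has been carried out for polynomials in Wigner matrices~\cite{GHW}. Like~\cite{CL}, these applications start from a local law.

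We prove universality for~\eqref{model} without a local law. The hypotheses involve only the Cauchy transform of each spectrum, and its derivative, at one non-real point. They are invariant under shifts and rescalings, so the theorem can be used far out in a heavy tail.

\subsection{Main Results and Structure of the Article}

For a probability measure $\mu$ on $\R$ let $G_\mu(z)=\int(z-x)^{-1}\mu(\dv x)$ and $h_\mu(z)=1/G_\mu(z)-z$. Unless $\mu$ is a point mass, $h_\mu$ maps the upper half-plane $\C_+$ into itself. The subordination equations of two measures $\mu_1,\mu_2$ at an energy $E\in\R$ are
\begin{equation}\label{sub}
\omega_2=E+h_{\mu_1}(\omega_1),\qquad \omega_1=E+h_{\mu_2}(\omega_2),\qquad \omega_1,\omega_2\in\C_+ .
\end{equation}
To a solution we attach
\[
\theta=\omega_1+\omega_2-E,\qquad \rho=\frac{\im\theta}{\pi|\theta|^2},\qquad
\tau_1=\frac{\im\omega_1}{\im\omega_2}h_{\mu_1}'(\omega_1),\qquad
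\tau_2=\frac{\im\omega_2}{\im\omega_1}h_{\mu_2}'(\omega_2).
\]
Then $G_{\mu_1}(\omega_1)=G_{\mu_2}(\omega_2)=1/\theta$, and $\rho$ is the density of $\mu_1\boxplus\mu_2$ at $E$. We will see that $|\tau_b|\le1$ for $b=1,2$, with equality only for two-point measures.

Let $\mu_1,\mu_2$ be the empirical eigenvalue distributions of $A,B\in\Herm(N)$. We call $E$ \emph{$\kappa$-regular} if~\eqref{sub} has a solution with
\[
\kappa\le\im\omega_1/\im\omega_2\le1/\kappa,\qquad |\tau_1|,|\tau_2|\le1-\kappa .
\]
Its \emph{conductance} is
\[
g=\pi N\rho\,\im\theta=N(\im\theta)^2/|\theta|^2 .
\]
Up to the factor $\pi$, this is the level broadening $\im\theta$ divided by the mean level spacing, as in Thouless' criterion~\cite{Th}. We write $\rho_k$ for the $k$-point correlation function of the eigenvalues $\lambda_j$ of $H$, normalised so that $\rho_1$ has total mass $N$.

\begin{theorem}[Conductance Criterion for the Sine Kernel]\label{T1}
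For all $k\in\mathbb N$ and $\kappa,x_0,\varepsilon>0$ there is a $g_0$ with the following property. For any $N$, any $A,B\in\Herm(N)$ and any $\kappa$-regular energy $E$ with $g\ge g_0$, the $k$-point correlation measure has a density in the window below, and
\[
\left|\frac1{(N\rho)^k}\,\rho_k\Big(E+\frac{x_1}{N\rho},\dots,E+\frac{x_k}{N\rho}\Big)-\det\Big[\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big]_{i,j=1}^k\right|\le\varepsilon
\]
for almost all $(x_1,\dots,x_k)\in(-x_0,x_0)^k$.
\end{theorem}

The \emph{bulk} $\mathcal B(\mu)$ of a measure $\mu$ is the set of $E$ at which $G_\mu(E+i0)$ exists, is finite and is not real. There we put $\rho_\mu(E)=-\im G_\mu(E+i0)/\pi$.

\begin{theorem}[Bulk Universality under Weak Convergence]\label{T2}
Let the empirical eigenvalue distributions of $A_N,B_N\in\Herm(N)$ converge weakly to probability measures $\mu_1,\mu_2$, each with at least three points in its support. Put $\mu=\mu_1\boxplus\mu_2$. Then $\mathcal B(\mu)$ is open and carries all of $\mu$ apart from its atoms. If $E_N\to E\in\mathcal B(\mu)$, all correlation functions of the points $N\rho_\mu(E)(\lambda_j-E_N)$ converge in $L^\infty_{\rm loc}$ to those of the sine process. In particular, these points converge in distribution to the sine process.
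\end{theorem}

By conditioning, the convergence in distribution extends to random spectra. It therefore holds for sums of any number $m=m(N)$ of independent invariant matrices, provided they can be grouped into two partial sums whose spectra converge in probability to such limits.

For stable ensembles no hypothesis on the spectral measure is needed. Their limiting level density may be random, as it is for a Gaussian ensemble with a random variance.

\begin{theorem}[Bulk Universality for Stable Ensembles]\label{T3}
Fix $\alpha\in(0,2]$. Let $Y_N\in\Herm(N)$ be invariant $\alpha$-stable random matrices whose empirical eigenvalue distributions $\mu_N$ converge in distribution to a random probability measure $\mu$. Assume that $\mu$ is not almost surely a point mass.
\begin{enumerate}
\item Almost surely $\mu$ is absolutely continuous and $\mathcal B(\mu)$ is an open set of full $\mu$-measure.
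\item Fix $E\in\R$ and a continuous $f\ge0$ of compact support. Let $(\mu,\mathcal L)$ be any subsequential limit in distribution of $\big(\mu_N,\exp[-\sum_jf(N(\lambda_j-E))]\big)$. Then, almost surely on $\{E\in\mathcal B(\mu)\}$, $\E[\mathcal L\,|\,\mu]$ is the Laplace functional at $f$ of the sine process with intensity $\rho_\mu(E)$.
\end{enumerate}
\end{theorem}

For deterministic $\mu$ this is convergence to the sine process at every bulk energy.

Our last result follows the statistics into the tail. Fix $0<\alpha<2$, $c_+>0$, $c_-\ge0$, $y_0\in\R$, and let $\nu(\dv\xi)=c_\pm|\xi|^{-1-\alpha}\dv\xi$ for $\pm\xi>0$. Define $Y_N$ by
\begin{equation}\label{rankone}
\log\E\, e^{i\tr Y_NT}=iy_0\tr T+N\iint\big(e^{i\xi v^\dagger Tv}-1-i\xi\,\mathbf 1_{|\xi|\le1}\,v^\dagger Tv\big)\,\nu(\dv\xi)\,\dv v,
\end{equation}
where $\dv v$ is the uniform distribution on the unit sphere of $\C^N$. These are the stable ensembles of~\cite{KZ} whose spectral measure lives on the two rank-one orbits. They are the matrix models of the free stable laws introduced in~\cite{BG,CD}.

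Let $\mathcal H_{M,t}$ be the Rosenzweig--Porter matrix~\cite{RP,KS}. It is Hermitian, its diagonal lists the points of a unit Poisson process on $[-M,M]$, and its entries above the diagonal are independent centred circular complex Gaussians of variance $t$.

\begin{theorem}[Transition from Sine to Poisson Statistics]\label{T4}
For $0\le t<\infty$ the spectrum of $\mathcal H_{M,t}$ converges in distribution as $M\to\infty$, in the vague topology, to a point process $\Pi_t$. Thus $\Pi_0$ is the Poisson process. Let $\Pi_\infty$ be the sine process. If $1\ll E\ll N^{1/\alpha}$ and
\[
c_+^2NE^{-2\alpha}\to t\in[0,\infty],
\]
then the points $c_+NE^{-1-\alpha}(\lambda_j-E)$ of the ensemble~\eqref{rankone} converge in distribution to $\Pi_t$.
\end{theorem}

The case $t=\infty$ follows from Theorem~\ref{T1}, with $g\sim\pi^2c_+^2NE^{-2\alpha}$. For these ensembles the criterion $g\to\infty$ thus reaches exactly to the scale at which the crossover begins.

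In Sec.~\ref{s2} we write $\rho_k$ as an integral whose dimension does not depend on $N$. A Kac--Rice formula separates a weight for $k$ eigenvectors from an average of characteristic polynomials. That average is reduced by Berezin's reproducing formula, which underlies Zirnbauer's colour-flavour transformation~\cite{Ber,Z,FK}. Maltsev and Osman~\cite{MO} used a similar separation for non-Hermitian matrices with a Gaussian component, and Mandt and Zirnbauer~\cite{MZ} proposed a supersymmetric approach to local statistics in free probability. The main work is to control both factors on their whole domains, uniformly in $A$ and $B$. This is done in Sec.~\ref{s3}, which proves Theorem~\ref{T1}. Theorems~\ref{T2}--\ref{T4} are proven in Sec.~\ref{s4}, and Sec.~\ref{s5} lists what remains open.

\section{Correlation Functions of a Sum}\label{s2}

\subsection{Normalisation and Non-degeneracy}

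In Secs.~\ref{s2} and~\ref{s3} the energy is $\kappa$-regular and $g$ is large. Constants $c,C>0$ depend only on $k,\kappa,x_0$, and $o(1)$ is uniform as $g\to\infty$. By compactness we may assume that $\tau_1$ and $\tau_2$ converge. The norm $\|\cdot\|$ is the Hilbert--Schmidt norm, and Lebesgue measures on matrix spaces are the Euclidean ones for this norm. A matrix acting on one factor of a tensor product is extended by the identity. We write $\langle T\rangle=\tr T/N$, $A_1=A$ and $A_2=B$. Every statement about $A$ has a counterpart for $B$.

Put $\eta_b=\im\omega_b$ and rescale so that $\im\theta=1$. The numbers $\omega_b-\eta_b\theta$ are then real and add up to $E$. We subtract them from $A_b$, which gives
\[
E=0,\qquad \omega_b=\eta_b\theta,\qquad \eta_1+\eta_2=1,\qquad \eta_b\ge c,\qquad g=N/|\theta|^2=\pi N\rho .
\]
We also set $q=\eta_1\eta_2|\theta|^2$. The number $|\theta|\ge1$ stays bounded in the bulk and diverges in a heavy tail. All estimates will be uniform in it.

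Let $A=\diag(a_1,\dots,a_N)$, and define
\[
R(a)=\frac1{\omega_1-a},\qquad u(a)=\sqrt{\frac{\eta_1}{\eta_2}}\,(\theta R(a)-1),\qquad w_j=\frac{\eta_1}{g}|R(a_j)|^2\le\frac Cg .
\]
The identities $\langle R(A)\rangle=1/\theta$ and $\bar R-R=2i\eta_1|R|^2$ give
\begin{equation}\label{mom}
\begin{gathered}
\langle u(A)\rangle=0,\qquad\langle|u(A)|^2\rangle=1,\qquad\langle u(A)^2\rangle=\tau_1,\qquad\sup_{a\in\R}|u(a)|\le C|\theta|,\\
\sum_jw_j=1,\qquad\sum_jw_ja_j=0,\qquad\sum_jw_ja_j^2=q .
\end{gathered}
\end{equation}
With $\zeta=\bar\theta/\theta$ they also give
\begin{equation}\label{frakg}
\mathfrak g_1:=\sum_jw_jR(a_j)=\frac{1-\zeta(\eta_1+\eta_2\tau_1)}{2i\eta_1}.
\end{equation}

\begin{lemma}[Non-degeneracy]\label{LN}
Let $K(a)=f(a)|R(a)|^2$, where $f$ is a matrix polynomial of degree at most two. Then
\[
\sup_{a\in\R}\|K(a)\|^2\le\frac Cg\sum_j\|K(a_j)\|^2 .
\]
\end{lemma}

\begin{proof}
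Each entry of $K$ has the form $c_0+c_1u+c_2\bar u$. By~\eqref{mom}, its mean square over the $a_j$ is at least $|c_0|^2+\kappa(|c_1|^2+|c_2|^2)$. Its supremum is at most $|c_0|+C|\theta|(|c_1|+|c_2|)$.
\end{proof}

\subsection{A Kac--Rice Formula}

For a uniformly distributed isometry $V:\C^k\to\C^N$, let $p_b$ be the density of
\[
S=V^\dagger A_bV,\qquad Q=V^\dagger A_b^2V-S^2 .
\]
Its existence and continuity are shown in subsection~\ref{s3.1}.

Fix a real diagonal $k\times k$ matrix $X$, and put $S_1=S$ and $S_2=X-S$. Under $\E_{S,Q}$ the isometries $V_1,V_2$ are independent, and $V_b$ is conditioned to give the pair $(S_b,Q)$. Extend the columns of $V_b$ and of $(-1)^{b-1}(A_bV_b-V_bS_b)Q^{-1/2}$ to a uniformly random orthonormal basis. In this basis the first $k$ columns of $A_b$ have the blocks $S_b$, $(-1)^{b-1}Q^{1/2}$ and $0$. Call the complementary diagonal block $A_b'\in\Herm(N-k)$, and put
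\[
\Phi=\E\Big[\prod_{i=1}^k\det(X_{ii}-A_1'-A_2')^2\,\Big|\,V_1,V_2\Big],\qquad
\mathcal W=\frac{p_1(S_1,Q)\,p_2(S_2,Q)}{\det Q^{N-2k}} .
\]
We denote the Vandermonde determinant by $\Delta$.

\begin{proposition}[Kac--Rice Formula]\label{PKR}
For Lebesgue-almost all pairs of spectra near the given pair,
\begin{equation}\label{KR}
\rho_k(X)=(2\pi)^{k(k-1)}\prod_{j=1}^k\frac{(N-k-j)!}{(N-j)!}\;\Delta(X)^2\int_{Q>0}\mathcal W\;\E_{S,Q}[\Phi]\,\dv S\,\dv Q .
\end{equation}
\end{proposition}

\begin{proof}
Randomise the two spectra independently, so that the Haar-conjugated matrices have continuous invariant densities $f_1,f_2$ of compact support. Weyl's formula in dimensions $N$ and $N-k$ gives
\[
\rho_k(X)=\frac{(2\pi)^{k(N-k)+k(k-1)/2}}{\prod_{j=1}^k(N-j)!}\,\Delta(X)^2\int(f_1*f_2)(X\oplus H')\prod_i\det(X_{ii}-H')^2\,\dv H' .
\]
In the convolution, the lower left blocks of the two summands are $T$ and $-T$. With $Q=T^\dagger T$, the Lebesgue measure on $\Herm(N)$ is the product of the uniform law of $TQ^{-1/2}$ and
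\[
c'\det Q^{N-2k}\,\dv S\,\dv Q\,\dv A',\qquad c'=\frac{(2\pi)^{k(N-k)-k(k-1)/2}}{\prod_{j=1}^k(N-k-j)!}.
\]
By invariance we may take $T$ to have the blocks $Q^{1/2}$ and $0$. Then $c'\det Q^{N-2k}f_b$ is the joint density of $(S_b,Q,A_b')$. This proves~\eqref{KR} averaged over the two spectra. The two averaging weights are arbitrary, so the claim follows by testing against a countable family of functions of $X$.
\end{proof}

\subsection{Duality for the Characteristic Polynomials}

Let $m=2k$, $N'=N-m$ and $Y=X\oplus X$. For $\Omega_1,\Omega_2\in\C^{m\times m}$ define, on $\C^k\otimes\C^m$,
\[
\G_b=V_b^\dagger(\Omega_b-A_b)^{-1}V_b,\qquad T_b=\Omega_b-S_b,\qquad\Theta=\Omega_1+\Omega_2-Y,
\]
\[
\mathcal M=(\G_1,\ 1)\,\mathcal C\binom{\G_2}{1},\qquad
\mathcal C=\begin{pmatrix}T_1+T_2-T_1Q^{-1}\Theta T_2&T_1Q^{-1}\Theta-1\\Q^{-1}\Theta T_2-1&-Q^{-1}\Theta\end{pmatrix}.
\]
Finally let
\[
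\mathcal N=\det(\Omega_1-A)\det(\Omega_2-B)\,\frac{\det\mathcal M}{\det Q^m}.
\]
Here $\Omega_b-A_b$ acts on $\C^N\otimes\C^m$. The determinants $\det Q$ and $\det\Theta$ are always taken on $\C^k$ and $\C^m$.

\begin{proposition}[Duality]\label{PD}
With $\Omega_1=\sqrt q\,Z$ and $\Omega_2=Y+\sqrt q\,(Z^\dagger)^{-1}$,
\begin{equation}\label{dual}
\Phi=\int_{\C^{m\times m}}\frac{\mathcal N}{\det\Theta^{N'}}\,\mathfrak n(\dv Z),\qquad
\mathfrak n(\dv Z)=\frac{\prod_{i,j=1}^m(N'+i+j-1)}{\pi^{m^2}\det(1+ZZ^\dagger)^{2m}}\,\dv Z .
\end{equation}
As a function of independent $\Omega_1,\Omega_2$, the numerator $\mathcal N$ is a linear combination of products $\det(\Omega_1+W)^{N'}\det(\Omega_2+W')^{N'}$ with $W,W'\in\C^{m\times m}$.
\end{proposition}

\begin{proof}
Berezin's formula~\cite{Ber}, see also~\cite[Sec.~2]{FK}, states that
\[
\int\frac{\det(Z+W)^{N'}\det(1+Z^\dagger W')^{N'}}{\det(1+Z^\dagger Z)^{N'}}\,\mathfrak n(\dv Z)=\det(W+W')^{N'} .
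\]
Let $\psi,\bar\psi$ be Grassmann vectors indexed by $\C^{N'}\otimes\C^m$. Write $[f]$ for the Berezin integral, normalised by $[e^{\bar\psi T\psi}]=\det T$. For all $f_1,f_2$ we claim that
\[
\int_{\U(N')}[f_1\cdot(f_2\circ U)]\,\dv U=\int\frac{[f_1e^{\bar\psi\Omega_1\psi}]\,[f_2e^{\bar\psi(\Omega_2-Y)\psi}]}{\det\Theta^{N'}}\,\mathfrak n(\dv Z).
\]
Both sides depend only on the $\U(N')$-invariant parts of $f_1$ and $f_2$. By the first fundamental theorem of invariant theory~\cite{Howe}, the invariants are spanned by the $e^{\bar\psi W\psi}$ with $W\in\C^{m\times m}$. For these the claim is Berezin's formula, rescaled by $\sqrt q$.

Now write $\det(Y-A_1'-A_2')$ as the Berezin integral of $e^{-\bar\Psi A_1'\Psi}e^{\bar\Psi(Y-A_2')\Psi}$, and apply the claim to the last $N'$ components of $\Psi$. Let $A_b''$ be the lower right $N'\times N'$ block of $A_b'$. Let $\G_b'$ be the upper left $km\times km$ block of $(\Omega_b-A_b')^{-1}$. After integrating the remaining components, the numerator is
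\[
\det(\Omega_1-A_1'')\det(\Omega_2-A_2'')\det\big((\G_1')^{-1}+(\G_2')^{-1}-\Theta\big).
\]
By the spanning property it is a linear combination of the stated kind. Schur complements give
\[
\det(\Omega_b-A_b'')=\det(\Omega_b-A_b)\det\G_b\det\G_b',\qquad Q^{1/2}\G_b'Q^{1/2}=T_b-\G_b^{-1}.
\]
Since $\Theta$ commutes with $Q$, we have $\G_1Q^{1/2}(\G_1'+\G_2'-\G_1'\Theta\G_2')Q^{1/2}\G_2=\mathcal M$. So the numerator equals $\mathcal N$.
\end{proof}

\section{Asymptotics at Large Conductance}\label{s3}

From now on $X=\pi\diag(x_1,\dots,x_k)/g$ with $|x_i|\le x_0$. The two factors in~\eqref{KR} have the exponential sizes $\mathcal E^{-1}$ and $\mathcal E$, where
\[
\mathcal E=|\det(\omega_1-A)\det(\omega_2-B)|^{2k}\,|\theta|^{-2kN}\exp\big(2N\re(1/\theta)\tr X\big).
\]

\subsection{The Weight of the Eigenvectors}\label{s3.1}

Put $t_b=\omega_b-S_b$, $P_b=Q+t_b^\dagger t_b$, $\Xi_b=\theta t_b^\dagger-P_b$, and
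\[
\xi=\Xi_1/\sigma,\qquad\sigma^2=\eta_1\eta_2|\theta|^4/N\asymp|\theta|^2/g .
\]
Explicitly,
\begin{equation}\label{Xi}
\Xi_1=q-Q-S^2+(\eta_1\bar\theta-\eta_2\theta)S,\qquad\im(\eta_1\bar\theta-\eta_2\theta)=-1 .
\end{equation}
Thus $(S,Q)\mapsto\Xi_1$ is a volume-preserving bijection from $\Herm(k)^2$ onto $\C^{k\times k}$. For bounded $\xi$ we have $S=o(|\theta|)$, $Q=q(1+o(1))$ and $P_b=\eta_b|\theta|^2(1+o(1))$.

We represent $p_1$ by Gaussian variables. Let
\[
y_j=\sqrt{w_j}\binom1{a_j/\sqrt q},\qquad D=N\begin{pmatrix}\eta_1&-\beta\\-\beta&\eta_2\end{pmatrix},\qquad\beta=\sqrt{\eta_1\eta_2}\,\frac{\re\theta}{|\theta|}.
\]
Then $\sum_jy_jy_j^\top=1$ by~\eqref{mom}, and each $e_j=D^{1/2}y_j$ is a unit vector. Since $\det D=\eta_1\eta_2Ng$, the eigenvalues $n\le N-n$ of $D$ satisfy $n\asymp g$.

For $\Gamma\in\C^{N\times k}$ with rows $\gamma_j$, let $M(\Gamma)=\sum_jy_jy_j^\top\otimes\gamma_j^\dagger\gamma_j$. This matrix lies in a $3k^2$-dimensional subspace of $\Herm(2k)$, on which we use the affine coordinates
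\begin{equation}\label{coord}
\big((\Gamma^\dagger\Gamma-N)/\sqrt N,\ \Gamma^\dagger u(A)\Gamma/\sqrt N\big)\in\Herm(k)\times\C^{k\times k}.
\end{equation}

Suppose the rows are independent centred complex Gaussians whose covariances are at least $\lambda$, with at most $3k^2$ exceptions. A linear functional of~\eqref{coord} is, up to a constant, $\sum_j\gamma_jK_j\gamma_j^\dagger$ with
\[
K_j=\big(K+u(a_j)K'+\overline{u(a_j)}K'^\dagger\big)/\sqrt N .
\]
Here $s^2=\sum_j\|K_j\|^2\asymp\|K\|^2+\|K'\|^2$, and $\|K_j\|^2\le Cs^2/g$ by Lemma~\ref{LN}. By concavity of the logarithm, the modulus of the characteristic function is at most
\begin{equation}\label{cf}
\prod_{j\text{ not exceptional}}(1+\lambda^2\|K_j\|^2)^{-1/2}\le(1+C\lambda^2s^2/g)^{-g/(4C)} .
\end{equation}
Therefore
\begin{equation}\label{sup}
M(\Gamma)\text{ has a continuous density bounded by }C\lambda^{-3k^2}.
\end{equation}

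Let $\mathfrak p$ be this density for standard Gaussian $\Gamma$. Then $W(M)=e^{\tr DM}\mathfrak p(M)$ is the density of the image of $\pi^{-Nk}\dv\Gamma$. In the polar decomposition $\diag(\sqrt{w_j})\Gamma=Vh$, with $h>0$ of size $k$, we have $M(\Gamma)=hM(S,Q)h$ and
\begin{equation}\label{polar}
M(S,Q)=\begin{pmatrix}1&S/\sqrt q\\S/\sqrt q&(Q+S^2)/q\end{pmatrix},\qquad
W\big(hM(S,Q)h\big)=\mathrm{const}\cdot\det h^{2N-6k}\,p_1(S,Q).
\end{equation}
In particular $p_1$ exists and is continuous.

Let $\phi_\tau$ be the following Gaussian density on $\C^{k\times k}$. The coordinates in an orthonormal basis of $\Herm(k)$ are independent and centred, with $\E|z|^2=1$ and $\E z^2=\tau$.

\begin{lemma}[Local Limit]\label{LL}
Uniformly for bounded $\xi$,
\[
p_1(S,Q)=\frac{\det P_1^N}{|\det(\omega_1-A)|^{2k}\,\sigma^{2k^2}}\big(\phi_{\tau_1}(\xi)+o(1)\big).
\]
Moreover, $V^\dagger R(A)V-\mathfrak g_1\to0$ in probability conditionally on $(S,Q)$.
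\end{lemma}

\begin{proof}
By Lindeberg's theorem,~\eqref{mom} and~\eqref{cf}, the density $\mathfrak p$ converges uniformly to the product of a standard Gaussian density and $\phi_{\tau_1}$.

For standard Gaussian $\Gamma$, the polar factor $V$ has the density $|\det(\omega_1-A)|^{2k}\det P_1^{-N}$ with respect to the uniform law. So $\tilde p=|\det(\omega_1-A)|^{2k}\det P_1^{-N}p_1$ is a probability density. Under it, $\xi$ converges in distribution to $\phi_{\tau_1}$. Indeed, $h\xi h$ is the second coordinate in~\eqref{coord}, and $h^2=\sum_jw_j\gamma_j^\dagger\gamma_j\to1$ in probability.

Now take $h=(P_1/\eta_1|\theta|^2)^{-1/2}=1+o(1)$ in~\eqref{polar}. Then $hM(S,Q)h$ has the coordinates $(0,h\xi h)$, so $\tilde p$ is a constant multiple of $\det h^{6k}\,\mathfrak p(0,h\xi h)$. The convergence in distribution identifies the constant and proves the first claim.

With the same $h$, the conditional law of $\diag(w_j^{-1/2})Vh$ is that of a Gaussian $\Gamma$ given the coordinates $(0,h\xi h)$. Include a fixed linear functional of $\sum_jw_jR(a_j)(\gamma_j^\dagger\gamma_j-1)$ in the Fourier inversion. This changes the $K_j$ by matrices whose squared norms sum to $O(1/g)$. The pointwise limit is unchanged, and a bound of the form~\eqref{cf} persists. So the conditional characteristic function of this sum tends to $1$.
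\end{proof}

For the global bound let $L=\log M(S,Q)$. The blocks $L_{ij}$ and $M_{ij}$ refer to a real orthonormal eigenbasis of $D$, with the eigenvalue $n$ first. Define the norm
\[
\ell=\ell(L)=\|L\|+|\theta|\,\|L_{12}\| .
\]
We can write $u(a_j)=e_j^\top\mathsf u\,e_j$ with $\mathsf u$ symmetric, $\|\mathsf u\|\le C|\theta|$ and $\tr\mathsf uD=0$. Hence
\[
\sqrt N\,\xi=n\mathsf u_{11}(M_{11}-M_{22})+2\sqrt{n(N-n)}\,\mathsf u_{12}M_{12}.
\]
In the original basis, $qQ^{-1}$ is a diagonal block of $M^{-1}$. Together these facts give
\begin{equation}\label{size}
\|\xi\|\le C\sqrt g\,\ell e^{\ell},\qquad\frac{\|S\|+\|\Xi_1\|}{|\theta|}+\frac{\|Q\|}q+q\|Q^{-1}\|\le Ce^{C\ell}.
\end{equation}

\begin{lemma}[Transversality]\label{LT}
We have $\ell\le C(\|L_{11}-L_{22}\|+|\theta|\,\|L_{12}\|)$.
\end{lemma}

\begin{proof}
We use operator norms and the original basis. Let $1\otimes L_0$ be the point of $1\otimes\Herm(k)$ closest to $L$, and let $d$ be its distance. It suffices to show that $t=\|L\|_{\rm op}\le Cd$.

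The upper left block of $e^L$ is $1$. If $t\le10$, this gives $e^{L_0}=1+O(d)$ and the claim. In general, Jensen's inequality gives $L_0\le d$ and so $L\le2d$. We may therefore assume that $t>10$ and that $Lv=-tv$ for a unit vector $v$.

Let $\Pi$ project onto the graph of $S/\sqrt q$, and let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $e^L\ge\Pi$, and $\Pi+J^\dagger\Pi J=1$ because $S$ is Hermitian. Since $J$ commutes with $1\otimes L_0$, we have $\|(L+t)Jv\|\le2d$. Thus $Jv$ lies within $4d/t$ of the spectral subspace $\{L\le-t/2\}$. On that subspace $\Pi$ has norm at most $e^{-t/4}$. Hence
\[
1\le\|\Pi v\|+\|\Pi Jv\|\le2e^{-t/4}+4d/t,
\]
and $t\le5d$.
\end{proof}

\begin{lemma}[Global Bound]\label{LG}
For all $S$ and all $Q>0$,
\[
p_1(S,Q)\le C\,p_1(0,q)\exp\big(\tr DL-cg\min(\ell,\ell^2)\big).
\]
\end{lemma}

\begin{proof}
Write $M=M(S,Q)$, and $\Lambda_j=y_j^\top\Lambda y_j\in\Herm(k)$ for $\Lambda\in\Herm(2k)$. Fix a small $\delta>0$. Put $s=\min(1,\delta/\ell)$, $L'=sL$, $M'=M^s$ and $\ell'=s\ell\le\delta$.

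\emph{Step 1: a tilt for $M'$.} We construct $\Lambda'>0$ with $\Lambda_j'\le2$ and
\begin{equation}\label{tilt}
\tr\Lambda'M'-Nk-\sum_j\log\det\Lambda_j'\le\tr DL'-cg\,\ell'^2 .
\end{equation}
Let $h=(M'_{22})^{-1/2}$, $F=hM'h-1$ and $\Lambda'=h\big(D-\tfrac12(DF+FD)\big)h$. Expanding the exponential gives $F_{22}=0$ and
\[
\begin{gathered}
F_{11}=L'_{11}-L'_{22}+O(\ell'^2),\qquad F_{12}=L'_{12}+O(\ell'^2/|\theta|),\\
\log\det M'_{ii}=\tr L'_{ii}+\tfrac12\|F_{12}\|^2+O(\ell'^3/|\theta|^2).
\end{gathered}
\]
We also have $\det(1+F_{11})=\det M'_{11}/\det M'_{22}$ and $\tr DF^2=n\|F_{11}\|^2+N\|F_{12}\|^2=O(g\ell'^2)$. It follows that
\[
N\log\det M'_{22}+\tr DF=\tr DL'+\tfrac12\tr DF^2+O(g\ell'^3).
\]
The matrix $\tilde F=D^{1/2}FD^{-1/2}$ is $O(\ell')$. Hence $\Lambda'>0$ and $\Lambda_j'=h(1-K_j)h\le2$, where $K_j$ is the Hermitian part of $e_j^\top\tilde Fe_j$. Moreover,
\[
\sum_j\tr K_j=\tr DF,\qquad\sum_j\|\tilde Fe_j\|^2=\tr DF^2,\qquad\tr\Lambda'M'=Nk-\tr DF^2 .
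\]
So the left side of~\eqref{tilt} equals
\[
\tr DL'-\tfrac12\sum_j\big(\|\tilde Fe_j\|^2-\|K_j\|^2\big)+O(g\ell'^3).
\]
Let $e^\perp$ be the rotation of $e\in\R^2$ by a right angle. By Pythagoras' theorem and Lemma~\ref{LN}, the last sum is at least
\[
\sum_j\|(e_j^\perp)^\top\tilde Fe_j\|^2\ge cg\sup_{|e|=1}\|(e^\perp)^\top\tilde Fe\|^2\ge cg\big(\|F_{11}\|^2+|\theta|^2\|F_{12}\|^2\big).
\]
Lemma~\ref{LT} now gives~\eqref{tilt} for small $\delta$.

\emph{Step 2: from $M'$ to $M$.} The function $\tr\Lambda M-\sum_j\log\det\Lambda_j$ is coercive on $\Lambda\ge0$. Let $\Lambda$ minimise it, and put $\Sigma_j=\Lambda_j^{-1}$. Variation in positive directions and along the ray of $\Lambda$ gives
\[
\sum_jy_jy_j^\top\otimes\Sigma_j\le M,\qquad\tr\Lambda M=Nk .
\]
Put $r=3k^2$, and let $\lambda$ be the $r$-th smallest of the $N$ numbers $\lambda_{\min}(\Sigma_j)$. For Gaussian rows with covariances $\Sigma_j$, the density at $M$ is $W(M)e^{-Nk}\prod_j\det\Sigma_j^{-1}$. Since $W(1)\asymp e^{Nk}$, the bound~\eqref{sup} yields
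\begin{equation}\label{Wbound}
W(M)\le C\,W(1)\,\lambda^{-r}\prod_j\det\Sigma_j .
\end{equation}

The map $(\Sigma_j)\mapsto\sum_jy_jy_j^\top\otimes\Sigma_j$ is positive and unital. The function $x^s$ is operator concave and operator monotone. The operator Jensen inequality~\cite{Choi} therefore gives $\sum_jy_jy_j^\top\otimes\Sigma_j^s\le M'$, and so $\sum_j\tr\Lambda_j'\Sigma_j^s\le\tr\Lambda'M'$.

Among the eigenvalues $x$ of the matrices $\Lambda_j'\Sigma_j^s$, at least $r$ are at most $2\lambda^s$. For $r$ of these we use $\log x\le x+1+s\log\lambda$. For all others we use $\log x\le x-1$. This gives
\[
s\sum_j\log\det\Sigma_j+\sum_j\log\det\Lambda_j'\le\tr\Lambda'M'-Nk+r(2+s\log\lambda).
\]
By~\eqref{tilt}, the logarithm of $\lambda^{-r}\prod_j\det\Sigma_j$ is at most $\tr DL-cgs\ell^2+2r/s$. Here $s\ell^2=\min(\ell^2,\delta\ell)$ and $1/s=\max(1,\ell/\delta)$. For large $g$ the lemma follows from~\eqref{Wbound} and~\eqref{polar}.
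\end{proof}

\begin{proposition}[Asymptotics of the Weight]\label{PW}
Uniformly for bounded $\xi$,
\[
\mathcal E\sigma^{2k^2}\mathcal W=(N\eta_1\eta_2)^{k^2}\big(\phi_{\tau_1}(\xi)\phi_{\tau_2}(\xi^\dagger)e^{\|\xi\|^2}+o(1)\big).
\]
For all $S$ and $Q>0$ we have $\mathcal E\sigma^{2k^2}\mathcal W\le CN^{k^2}e^{-cg\min(\ell,\ell^2)}$.
\end{proposition}

\begin{proof}
Put $\Xi=t_1^\dagger t_2-Q=\Xi_1-t_1^\dagger X$. For bounded $\xi$, equation~\eqref{Xi} and its counterpart for $B$ show that both $\Xi$ and $\Xi_2^\dagger$ equal $\sigma(\xi+o(1))$. The Gram matrix of $\left(\begin{smallmatrix}t_1&t_2\\-Q^{1/2}&Q^{1/2}\end{smallmatrix}\right)$ gives
\[
\det\begin{pmatrix}P_1&\Xi\\\Xi^\dagger&P_2\end{pmatrix}=\det Q\,|\det(\theta-X)|^2 .
\]
Hence $(\det P_1\det P_2/\det Q)^N=|\det(\theta-X)|^{2N}e^{\|\xi\|^2+o(1)}$. The first claim follows from Lemma~\ref{LL}, because $N\|X\|^2/|\theta|^2=o(1)$ and $q^2/\sigma^2=N\eta_1\eta_2$.

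For the second claim let $L(s)=\log M(S-sX,Q)$, so that $L(0)=L$. Apply Lemma~\ref{LG} to $B$ and conjugate by $\diag(1,-1)$. This turns the matrix $D$ belonging to $B$ into $N-D$, so
\[
p_2(S_2,Q)\le Cp_2(0,q)\exp\tr\big((N-D)L(1)\big).
\]
Along the path we have $\dot M=KM+MK^\dagger$, where $K=-\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)\otimes X/\sqrt q$ and $\|K\|\le C/(g|\theta|)$. Differentiate the logarithm in an eigenbasis of $M$, and use $|x/(e^x-1)-1|\le|x|$. The result is
\[
\dot L=K+K^\dagger+[L,K'],\qquad\|K'\|\le2\|K\| .
\]
Thus $\ell(\dot L)\le C(1+\ell(L(s)))/g$, and $\ell(L(s))\le C(1+\ell)$ by Gronwall's inequality. Since $\|[D,L(s)]\|\le CN\ell(L(s))/|\theta|$, we obtain
\[
\tr(N-D)\dot L=-2N\re(1/\theta)\tr X+O(1+\ell).
\]
Consequently
\[
\tr DL+\tr(N-D)L(1)=N\log\det(Q/q)-2N\re(1/\theta)\tr X+O(1+\ell).
\]
Multiply the bounds for $p_1$ and $p_2$. The first claim at $X=S=0$, $Q=q$ evaluates $p_1(0,q)p_2(0,q)$. The factor $e^{C\ell}$ is absorbed by decreasing $c$.
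\end{proof}

\subsection{The Characteristic Polynomials}

Let $c_k=\prod_{i,j=1}^k(i+j-1)$ and
\[
I(x)=\frac1{c_k}\int_{\U(2k)}\exp\big(-i\pi\tr[\diag(x,x)\,U\diag(1_k,-1_k)U^\dagger]\big)\,\dv U .
\]

\begin{proposition}[Asymptotics of $\Phi$]\label{PP}
For all $V_1,V_2$ we have $\Phi\le C\mathcal Eg^{k^2}e^{C\ell}$. If $\xi$ is bounded and $V_b^\dagger(\omega_b-A_b)^{-1}V_b=\mathfrak g_b+o(1)$ for $b=1,2$, then
\[
\Phi=\mathcal E\Big(\frac{g\,|1-\tau_1\tau_2|}{\eta_1\eta_2}\Big)^{k^2}\big(I(x)+o(1)\big).
\]
\end{proposition}

\begin{proof}
Let $\mathcal S_b$ be the set of normal $m\times m$ matrices with eigenvalues in $\{\omega_b,\bar\omega_b\}$. Let $d_b$ be the distance from $\Omega_b$ to $\mathcal S_b$, and put $\chi(d)=\min(d^2,d,|\theta|)$.

\emph{Step 1: the matrix $\mathcal C$.} It is a polynomial in $\Omega_1-\omega_1$, $\Omega_2-\omega_2$ and $Y$. Its coefficients are built from constants, from products of $Q^{-1}$ with at most two of $\theta,t_1,t_2$, and from the one further expression
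\[
t_1+t_2-\theta t_1Q^{-1}t_2=-X-\theta t_1Q^{-1}(\Xi^\dagger t_1^{-1}+2i\eta_2).
\]
We have $\|t_1^{-1}\|\le C$ and $t_1^{-1}=Q^{-1}(t_2^\dagger-\Xi^\dagger t_1^{-1})$. With~\eqref{size} this gives $\|t_1^{-1}\|\le Ce^{C\ell}/|\theta|$, and therefore
\[
\|\mathcal C\|\le Ce^{C\ell}(1+d_1+d_2)^3 .
\]
For bounded $\xi$, the same identities show that every coefficient is within $o(1)$ of its value at $S=X=0$, $Q=q$. Finally, by the Cauchy--Binet formula,
\[
|\det\mathcal M|\le\|\mathcal C\|^{km}\prod_{b=1,2}\det(1+\G_b\G_b^\dagger)^{1/2}.
\]

\emph{Step 2: a bound for each matrix.} Put $\mathcal P_b(\Omega)=(q+\Omega\Omega^\dagger)/(\eta_b|\theta|^2)\ge c$. For arbitrary $\Omega_1$, with $\mathcal P=\mathcal P_1(\Omega_1)$, we claim that
\begin{equation}\label{Jensen}
|\det(\Omega_1-A)|\det(1+\G_1\G_1^\dagger)^{1/2}\le C|\det(\omega_1-A)|^m\det\mathcal P^{N/2}\,e^{-cg\chi(d_1)} .
\end{equation}
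Let $F(a)=\mathcal P^{-1/2}(\Omega_1-a)R(a)$, $K(a)=F(a)F(a)^\dagger-1$ and $\mathcal D=\sup_a\|K(a)\|$. By~\eqref{mom}, $\sum_jK(a_j)=0$. So the $Nm$ squared singular values $s_1\le s_2\le\cdots$ of $\bigoplus_jF(a_j)$ have mean $1$.

The $i$-th largest squared singular value of $\G_1$ is at most $C/s_i$. Hence the square of the left side of~\eqref{Jensen} is at most
\[
C|\det(\omega_1-A)|^{2m}\det\mathcal P^N\prod_{i\le km}\max(1,s_i)\prod_{i>km}s_i .
\]
We use $\log s\le s-1-(s-1)^2/(2\max(1,s))$. For $s\le1$ the right side is at least $-3/2$, so the $km$ modified factors cost only a constant. By Lemma~\ref{LN} the product is at most $C\exp(-cg\mathcal D^2/(1+\mathcal D))$.

It remains to show that $\mathcal D\ge c\min(d_1,|\theta|)$. Write $\Omega_1=\re\omega_1+i\eta_1O$, and put
\[
J=\tfrac{i\eta_1}2(OO^\dagger-1+O-O^\dagger).
\]
The set $\mathcal S_1$ corresponds to Hermitian unitary $O$, so $\|J\|\ge cd_1$. A direct calculation gives
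\[
(\Omega_1-a)(\Omega_1-a)^\dagger|R(a)|^2=1+R(a)J+\overline{R(a)}J^\dagger,\qquad\mathcal P=1+J/\theta+J^\dagger/\bar\theta .
\]
As $a$ varies, $R(a)$ runs over a circle of diameter $1/\eta_1$. Thus $\|\mathcal P^{-1/2}J\mathcal P^{-1/2}\|\le C\mathcal D$, and $\|J\|\le C\mathcal D(1+\|J\|/|\theta|)$. This proves~\eqref{Jensen}.

\emph{Step 3: localisation.} For independent $\Omega_1,\Omega_2$ put
\[
\Psi=|\mathcal N|\,\big(|\theta|^{2m}\det\mathcal P_1(\Omega_1)\det\mathcal P_2(\Omega_2-Y)\big)^{-N'/2}.
\]
On the domain of~\eqref{dual}, $\Psi$ is the modulus of the integrand.

The map $\Omega\mapsto\Omega^\dagger(q+\Omega\Omega^\dagger)^{-1}$ is bounded by $C/\sqrt q$, is $C/q$-Lipschitz, and equals $1/\theta$ at $\Omega=\omega_2$. Therefore
\[
\frac N2\log\frac{\det\mathcal P_2(\Omega_2)}{\det\mathcal P_2(\Omega_2-Y)}=N\re(1/\theta)\tr Y+O\big(\min(1+d_2,|\theta|)\big).
\]
Together with Steps 1 and 2 this gives
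\begin{equation}\label{Psi}
\Psi\le C\mathcal Ee^{C\ell}(1+d_1+d_2)^C\,e^{-cg(\chi(d_1)+\chi(d_2))}.
\end{equation}

To remove the polynomial growth, write $\Omega_1=\sqrt qZ_1Z_2^{-1}$, where $\binom{Z_1}{Z_2}$ consists of $m$ columns of a matrix in $\U(2m)$. Write $\Omega_2-Y$ in the same way. By Proposition~\ref{PD}, $\Psi$ becomes the modulus of a polynomial of degree at most $2mN$ on $\U(2m)^2$. By Bernstein's inequality its Lipschitz constant is at most $CN\sup\Psi$. The points at which both inverted blocks have norm at most $N^2$ are $CN^{-2}$-dense. Using~\eqref{Psi} at these points gives $\sup\Psi\le\mathcal Ee^{C\ell}N^C$.

The set $\|Z\|+\|Z^{-1}\|\ge N^{C'}$ has $\mathfrak n$-measure $O(N^{m^2-2C'})$, so it is negligible for large $C'$. Outside this set, the region $\max(d_1,d_2)\ge|\theta|$ is negligible by~\eqref{Psi}, because $g|\theta|\ge\sqrt N$. On the remaining region,
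\[
\Psi\,\mathfrak n(\dv Z)\le C\mathcal Ee^{C\ell}\,g^{m^2}e^{-cg\min(d_1,d_1^2)}\,\dv\Omega_1 .
\]
The component of $\mathcal S_1$ on which $\omega_1$ has multiplicity $p$ is a Grassmannian of real dimension $2p(m-p)$, of size comparable to $1$, in $\R^{2m^2}$. It contributes $O(\mathcal Ee^{C\ell}g^{p(m-p)})$. This proves the upper bound. It also shows that the leading term comes from an $O(g^{-1/2})$-neighbourhood of the component $p=k$, and it provides the domination needed there.

\emph{Step 4: the leading term.} Near that component we use the block Schur decomposition
\[
\Omega_1=U\begin{pmatrix}\omega_1+\iota\theta z_+&\iota|\theta|z_0\\0&\bar\omega_1+\iota\bar\theta z_-\end{pmatrix}U^\dagger,\qquad\iota=\sqrt{\frac{\eta_1}{N\eta_2}},
\]
with bounded $z_+,z_-,z_0\in\C^{k\times k}$. Before rescaling, its Jacobian is $(2\eta_1)^{2k^2}(1+o(1))$, and the Grassmannian has volume $\pi^{k^2}/c_k$. Also $1+ZZ^\dagger=(1+o(1))/\eta_2$. So the measure $\mathfrak n$ becomes
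\[
(1+o(1))\,c_k^{-1}(4g\eta_1\eta_2)^{k^2}\,\pi^{-3k^2}\,\dv U\,\dv z_+\dv z_-\dv z_0 .
\]

First set $Y=0$ in $\det(\Omega_1-A)\det(\Omega_2-B)\det\Theta^{-N}$. Then $U^\dagger\Omega_2U$ is block triangular. Its first diagonal block is $\omega_2-(\eta_2/\eta_1)\iota\theta z_+^\dagger+O(1/g)$, and the second is analogous. Only $\det\Theta=\det(q+\Omega_1^\dagger\Omega_1)/\det\Omega_1^\dagger$ depends on $z_0$.

Expand the logarithm, using $\langle R(A)^2\rangle=\theta^{-2}(1+\tau_1\eta_2/\eta_1)$. The terms linear in the deviations of the diagonal blocks cancel. The cubic terms are $O(g^{-1/2})$, because $\sum_j|R(a_j)|^3\le Cg$. Relative to the value on $\mathcal S_1$, the exponent is
\[
-\|z_+\|^2-\|z_-\|^2-\|z_0\|^2-\tfrac12\tr\big(\tau_1z_+^2+\tau_2z_+^{\dagger2}+\bar\tau_1z_-^2+\bar\tau_2z_-^{\dagger2}\big)+o(1).
\]
The Gaussian integral with respect to $\pi^{-3k^2}\dv z_+\dv z_-\dv z_0$ equals $|1-\tau_1\tau_2|^{-k^2}$.

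We have $\|Y\|\le C/g$ and $\tr|\omega_2-B|^{-2}\le Cg$. So restoring $Y$ multiplies $\det(\Omega_2-B)$ by
\[
\exp\big(N\tr[YU\diag(1_k/\theta,1_k/\bar\theta)U^\dagger]+o(1)\big).
\]
Since $N/\theta=N\re(1/\theta)-ig$, this yields the exponential factor in $\mathcal E$ and the integrand of $I(x)$.

Next, $\det\Theta^m/\det Q^m=(\eta_1\eta_2)^{-2k^2}+o(1)$. By Step 1 and the hypothesis, $\det\mathcal M=|\mathcal M_0|^{2k^2}+o(1)$, where
\[
\mathcal M_0=(\mathfrak g_1,\ 1)\begin{pmatrix}-\frac{2i}\zeta&\frac1{\eta_2\zeta}-1\\[3pt]\frac1{\eta_1\zeta}-1&\frac{\zeta-1}{2i\eta_1\eta_2\zeta}\end{pmatrix}\binom{\mathfrak g_2}1=\frac{\zeta(1-\tau_1\tau_2)}{2i}.
\]
The last equality uses~\eqref{frakg} and $\eta_1+\eta_2=1$. The product of all these factors is the stated formula.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

First let the two spectra be such that~\eqref{KR} holds. Substitute $\dv S\,\dv Q=\sigma^{2k^2}\dv\xi$. By Propositions~\ref{PW} and~\ref{PP} and by~\eqref{size},
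\[
\sigma^{2k^2}\mathcal W\,\E_{S,Q}[\Phi]\le C(Ng)^{k^2}(1+\|\xi\|^2/g)^{-cg}.
\]
So dominated convergence applies. For bounded $\xi$, Lemma~\ref{LL} supplies the hypothesis of Proposition~\ref{PP} in probability. This is enough, because of the uniform bound on $\Phi$. The remaining integral factorises into $k^2$ planar Gaussian integrals:
\[
\int\phi_{\tau_1}(\xi)\phi_{\tau_2}(\xi^\dagger)e^{\|\xi\|^2}\dv\xi=(\pi|1-\tau_1\tau_2|)^{-k^2}.
\]
The dependence on $\eta_b$ and $\tau_b$ cancels. The factorials in~\eqref{KR} give $N^{-k^2}(1+o(1))$, and we obtain
\[
(\pi/g)^k\rho_k(X)=(2\pi)^{k(k-1)}\Delta(x)^2I(x)+o(1).
\]

The main term is the sine determinant by a standard identity, compare~\cite{BrH}. Indeed, replace $\diag(x,x)$ by $\diag(y_1,\dots,y_{2k})$ in the definition of $I$. The Harish-Chandra--Itzykson--Zuber formula turns it into
\[
\sum_{|J|=k}\frac{\exp\big(i\pi\sum_{j\in J}y_j-i\pi\sum_{l\notin J}y_l\big)}{\prod_{j\in J,\,l\notin J}2\pi i(y_j-y_l)} .
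\]
Expanding $\det[\sin\pi(y_i-y_{k+j})/\pi(y_i-y_{k+j})]$ into exponentials and Cauchy minors gives the same sum, multiplied by $(2\pi)^{k(k-1)}\Delta(y_1,\dots,y_k)\Delta(y_{k+1},\dots,y_{2k})$.

Now let $A,B$ be any pair as in the theorem. The Jacobian of~\eqref{sub} is $1-\tau_1\tau_2\ne0$. So for all nearby spectra $E$ is $\kappa/2$-regular, and $g$ and $\rho$ vary continuously. The estimate holds for almost all of these spectra. The correlation measures depend weakly continuously on the spectra, and a uniform bound on densities survives weak limits. The estimate therefore holds for $A,B$.\qed

\section{Stable Invariant Ensembles}\label{s4}

The auxiliary notation of Secs.~\ref{s2} and~\ref{s3} is no longer in force, apart from $\langle\cdot\rangle$.

\subsection{The Bulk: Proofs of Theorems~\ref{T2} and~\ref{T3}}

We use four known facts about $\mu=\mu_1\boxplus\mu_2$.
\begin{enumerate}
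\item[(a)] With $z\in\C_+$ in place of $E$, the system~\eqref{sub} has a unique solution, and $G_\mu(z)=G_{\mu_b}(\omega_b)=1/(\omega_1+\omega_2-z)$, see~\cite{BB}.
\item[(b)] If neither $\mu_b$ is a point mass, then $\mu$ has no singular continuous part~\cite{Bel}.
\item[(c)] If $\mathfrak a(\cdot)$ is the largest mass of a point, then $\mathfrak a(\mu)=(\mathfrak a(\mu_1)+\mathfrak a(\mu_2)-1)_+$, see~\cite{BV2}.
\item[(d)] If the eigenvalue distributions of $A_N,B_N$ converge weakly to $\mu_1,\mu_2$, then that of~\eqref{model} converges to $\mu$ in probability. For bounded matrices this is~\cite{V}. The general case follows by truncation, the rank inequality and the weak continuity of $\boxplus$, see~\cite{BV1}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $E\in\mathcal B(\mu)$, and let $z=E+i\eta$ with $\eta\downarrow0$. By (a), $\omega_1+\omega_2$ converges to a point of $\C_+$. Along a subsequence one of the two terms, say $\omega_1$, has imaginary part bounded below. It is bounded, since otherwise $G_{\mu_1}(\omega_1)$ would accumulate at $0$. So it has a limit point in $\C_+$, and then so has $\omega_2=z+h_{\mu_1}(\omega_1)$. This gives a solution of~\eqref{sub} at $E$.

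As in~\eqref{mom}, $\tau_1=\int u^2\dv\mu_1$ with $\int|u|^2\dv\mu_1=1$, where $u$ maps $\R$ injectively into a circle. If $|\tau_1|=1$, the image of the support lies on a line and has at most two points. Hence $|\tau_1|<1$, and likewise $|\tau_2|<1$.

Thus $\omega_1$ is a simple zero of $\omega\mapsto E+h_{\mu_2}(E+h_{\mu_1}(\omega))-\omega$. By Hurwitz' theorem it persists under small complex changes of $E$ and under weak perturbations of $\mu_1,\mu_2$. By the uniqueness in (a), $G_\mu$ extends analytically across $E$, so $\mathcal B(\mu)$ is open. It carries the absolutely continuous part of $\mu$ by Fatou's theorem, and by (b) the rest of $\mu$ is atomic.

For $A_N,B_N,E_N$ we obtain solutions whose parameters converge to the limiting ones. So $E_N$ is $\kappa$-regular for a fixed $\kappa$, and $g\asymp N$. Theorem~\ref{T1} applies. Convergence in distribution follows because the sine process is determined by its correlation functions.
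\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By stability and invariance, $Y_N$ has the law of $2^{-1/\alpha}(Y_N'+UY_N''U^\dagger)+b_N$. Here $Y_N',Y_N''$ are independent copies of $Y_N$, and $b_N\in\R$. By Skorokhod's theorem we may assume that their eigenvalue distributions converge almost surely to independent copies $\mu',\mu''$ of $\mu$.

By (d) and tightness, $b_N$ is bounded. We pass to a subsequence on which it converges. Then $\mu_N$ converges in probability to $\mu=\mu_1\boxplus\mu_2$, where $\mu_1,\mu_2$ are affine images of $\mu',\mu''$.

By (c), $\mathfrak a(\mu)\le\mathfrak a(\mu')$. These two variables have the same law, so they agree almost surely. By (c) again, almost surely $\mathfrak a(\mu')=0$ or $\mathfrak a(\mu'')=1$. The second event has probability less than one and is independent of the first. So $\mu'$ almost surely has no atoms, and the same holds for $\mu''$ and $\mu$.

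Now apply Theorem~\ref{T2} conditionally on the spectra of $Y_N',Y_N''$. This gives statement 1. It also shows that the conditional Laplace functionals converge almost surely on $\{E\in\mathcal B(\mu)\}$ to the claimed limit. Testing against bounded measurable functions of $\mu$ gives statement 2.
\end{proof}

\subsection{The Tail: Proof of Theorem~\ref{T4}}

Put $\epsilon=E^{-\alpha}\to0$ and $K=N\epsilon\to\infty$. Up to a scalar shift that tends to zero, $Y_N/E$ is the sum $Y$ of the matrices $\xi vv^\dagger$ over a Poisson process of intensity $K\nu(\dv\xi)\dv v$, compensated on $|\xi|\le1$. So we have to study the points $c_+K(\lambda_j(Y)-e)$ for a sequence $e\to1$.

For $\im w<0$ let
\begin{equation}\label{calR}
\mathcal R(w)=\int\Big(\frac\xi{1-\xi w}-\xi\mathbf 1_{|\xi|\le1}\Big)\nu(\dv\xi).
\end{equation}
Its derivative is homogeneous of degree $\alpha-2$. So $\mathcal R(w)=C_1+C_2w^{\alpha-1}$, or $C_1+C_2\log w$ if $\alpha=1$. In particular $|w\mathcal R(w)|\le C(1+|w|^2)$, and $\mathcal R$ extends continuously to $w=1$. Its value there is $\mathcal R(1)=r-i\pi c_+$ for some $r\in\R$.

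We need an estimate for a slightly larger class of matrices. Let $\tilde Y$ be defined like $Y$, with a measure $\tilde\nu\le\nu$ and an added real scalar $\epsilon\tilde r$. Let $\tilde{\mathcal R}$ be $\tilde r$ plus the integral~\eqref{calR} for $\tilde\nu$. Put $G=(z-\tilde Y)^{-1}$, $\eta=\im z$ and $w=v^\dagger Gv$, where $v$ is an independent uniform unit vector. Note that $\im(1/w)\ge\eta$. The following argument is a Poisson version of the rank-one method of Mar\v cenko and Pastur~\cite{MP}.

\begin{lemma}[Resolvent in the Tail]\label{LR}
Let $\psi=\epsilon+N^{-1/2}$. Fix $\delta>0$ and $\beta\ge1$, and let $\delta\psi\le\eta_0\le1$. Assume that $|w\tilde{\mathcal R}(w)|\le\beta(1+|w|^2)$ whenever $\im(1/w)\ge\eta_0$. Then for large $N$, $\re z\in[\frac12,2]$ and $\eta\in[\eta_0,1]$,
\begin{equation}\label{apriori}
z\,\E w-1=\epsilon\,\E[w\tilde{\mathcal R}(w)],\qquad\E|w-1/z|^2\le C\beta^2\psi^2,\qquad\Var\langle G\rangle\le\frac{C\beta^2\epsilon}{N\eta}.
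\end{equation}
The constant $C$ depends only on $\nu$ and $\delta$.
\end{lemma}

\begin{proof}
Adding $\xi vv^\dagger$ to $\tilde Y$ changes $w$ into $w/(1-\xi w)$. It increases $\tr G$ by $\xi v^\dagger G^2v/(1-\xi w)$, and $|v^\dagger G^2v|\le|\im w|/\eta$. Apply Mecke's formula~\cite{LP} to $z\tr G-N=\tr\tilde YG$, first with truncated jumps. This gives the identity in~\eqref{apriori}.

Put $\mathcal V=\E|w-1/z|^2$. The identity gives
\[
|\E w-1/z|\le C\beta\epsilon(1+\mathcal V),\qquad\E|\im w|=|\im\E w|\le C\beta\eta(1+\mathcal V).
\]
The Poincar\'e inequality for Poisson processes~\cite{LP} bounds a variance by the integrated mean square effect of one added point. Hence
\[
\Var\langle G\rangle\le\frac\epsilon{N\eta^2}\,\E[\im w\,\im\mathcal R(w)]\le\frac{C\epsilon}{N\eta^2}\big(\E|\im w|+\mathcal V\big).
\]
For the last step, note that $\mathcal R(w)$ is bounded if $|w-1/z|\le1/(2|z|)$, and that otherwise $|w\mathcal R(w)|\le C|w-1/z|^2$. We also have
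\[
\Var(w\,|\,\tilde Y)\le\langle GG^\dagger\rangle/N=|\im\langle G\rangle|/(N\eta).
\]
Adding the three contributions and using $\eta\ge\delta\psi$, we find
\[
\mathcal V\le C\beta^2\psi^2(1+\mathcal V)^2+C\epsilon\mathcal V .
\]
The function $\mathcal V$ is continuous in $\eta$ and is at most $4$ at $\eta=1$. Since $\psi\to0$, it stays below $C\beta^2\psi^2$ down to $\eta_0$. The variance bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4} for $t=\infty$]
Here $N\epsilon^2\to\infty$ and $\psi\sim\epsilon$. The matrix $Y$ is the sum of two independent invariant matrices with $\tilde\nu=\nu/2$. For each of them, and for $z=e+\epsilon\zeta$ with fixed $\zeta\in\C_+$, Lemma~\ref{LR} gives
\[
\langle G\rangle=1/z+\tfrac\epsilon2\big(\mathcal R(1)+o(1)\big)\quad\text{in probability}.
\]
Let $\mu_1,\mu_2$ be their eigenvalue distributions. The functions $\zeta\mapsto h_{\mu_b}(e+\epsilon\zeta)/\epsilon$ then converge in probability to the constant $-\mathcal R(1)/2\in\C_+$. They have non-negative imaginary part, so the convergence is locally uniform.

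Hence, with probability tending to one,~\eqref{sub} has a solution at the energy $e$ with
\[
\omega_b=e-\tfrac\epsilon2\mathcal R(1)+o(\epsilon),\qquad\tau_b=o(1).
\]
So $e$ is $\frac12$-regular, $N\rho\sim c_+K$, and $g\sim\pi^2c_+^2N\epsilon^2\to\infty$. Apply Theorem~\ref{T1} conditionally on the two spectra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4} for $t<\infty$]
Now $\psi\le C/K$. Fix $\zeta\in\C_+$ and a large $M$. Put $z=e+\zeta/K$, and let $I$ be the interval with centre $e-\epsilon r$ and length $2M/K$. We write $o_M(1)$ for quantities that vanish when first $N\to\infty$ and then $M\to\infty$.

We show that the jumps outside $I$ only produce the shift $\epsilon r$. Let $Y^I$ be the uncompensated sum of the jumps with $\xi\in I$. Let $(Z_s)$ be an independent L\'evy process with $Y=Y^I+Z_1$, and set
\[
Y(s)=Y^I+Z_s+(1-s)\epsilon r,\qquad\mathcal J(w)=\int_I\frac{\xi\,\nu(\dv\xi)}{1-\xi w},\qquad\mathcal F=\mathcal R-\mathcal J-r .
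\]
The matrix $Y(s)$ has $\tilde{\mathcal R}=s\mathcal R+(1-s)(r+\mathcal J)$. Moreover, $|w\mathcal J(w)|\le C\log M$ when $\im(1/w)\ge\im z$. So Lemma~\ref{LR} gives, uniformly in $s\in[0,1]$,
\[
\E|w-1/z|^2\le C(\log M)^2/K^2 .
\]
We claim that
\begin{equation}\label{key}
\E\big[|\mathcal F(w)|\,|\im w|\big]=o_M(1)/K .
\end{equation}
We distinguish three cases.
\begin{itemize}
\item If $|w-1/z|\le\sqrt M/K$, then $1/w$ lies within $C\sqrt M/K$ of the centre of $I$. So $\mathcal J(w)=-i\pi c_++O(M^{-1/2})+o(1)$ and $\mathcal F(w)=O(M^{-1/2})+o(1)$. Since $\E|\im w|\le C\log M/K$, this case contributes $o_M(1)/K$.
\item If $\sqrt M/K<|w-1/z|\le\frac12$, the integrand is at most $C|w-1/z|\log M$. This case contributes at most $C(\log M)^3/(K\sqrt M)$.
\item If $|w-1/z|>\frac12$, the integrand is at most $C|w-1/z|^2\log M$. This case contributes at most $C(\log M)^3/K^2$.
\end{itemize}
This proves~\eqref{key}.

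Let $G_s=(z-Y(s))^{-1}$. By the rank-one formula above, $\tr G_s$ is a martingale plus a drift. The drift has the rate $K\int\mathcal F(w)\,v^\dagger G_s^2v\,\dv v$. The predictable quadratic variation has rate at most $K\eta^{-2}\int\im w\,\im\mathcal F(w)\,\dv v$. Since $\eta\asymp1/K$, the bound~\eqref{key} controls both terms and gives
\begin{equation}\label{compare}
\E|\tr G_1-\tr G_0|=K\,o_M(1).
\end{equation}

Consider the measures $\mathfrak m_s=\sum_j\lambda_j^2\,\delta_{K(\lambda_j-e)}$, formed with the eigenvalues of $Y(s)$. They satisfy
\[
\int\frac{\im\zeta}{|\zeta-x|^2}\,\mathfrak m_s(\dv x)=-\frac1K\im\big(z^2\tr G_s-Nz\big).
\]
For $s=1$ the expectation is bounded by~\eqref{apriori}, so the measures $\mathfrak m_1$ are tight. By~\eqref{compare}, for large $M$ and then large $N$ it is also bounded for $s=0$.

A continuous $f$ of compact support can be approximated by linear combinations of these Poisson kernels, with an error that is an arbitrarily small multiple of $(1+x^2)^{-1}$. Hence~\eqref{compare} gives
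\[
\E|\mathfrak m_1(f)-\mathfrak m_0(f)|=o_M(1).
\]
On the support of $f$ the weights $\lambda_j^2$ tend to $1$.

The eigenvalues of $Y(0)-\epsilon r$ are zero and those of the matrix $(\sqrt{\xi_i\xi_j}\,v_i^\dagger v_j)$ indexed by the jumps in $I$. The number of these jumps is tight. The points $K(\xi_i+\epsilon r-e)$ converge to a Poisson process of intensity $c_+$ on $[-M,M]$. The variables $\sqrt N\,v_i^\dagger v_j$ with $i<j$ converge to independent standard complex Gaussians. Since $c_+^2K^2/N\to t$, the points $c_+K(\lambda_j(Y(0))-e)$ converge to the spectrum of $\mathcal H_{c_+M,t}$.

Every subsequential limit of the points $c_+K(\lambda_j(Y)-e)$ is therefore the limit of these spectra as $M\to\infty$. This proves both the existence of $\Pi_t$ and the convergence to it.
\end{proof}

\section{Concluding Remarks}\label{s5}

The results give a mechanism for the transition observed in~\cite{KM}. Each summand broadens the levels of the other. At a regular energy, sine statistics appear as soon as this broadening covers many level spacings. In the tail of the free stable models the broadening is of order $E^{1-\alpha}$ and the spacing is of order $E^{1+\alpha}/N$. The two meet at $E\asymp N^{1/(2\alpha)}$. Beyond that scale the local statistics are those of the Poisson jumps themselves. The law of the eigenvectors is the same in all three regimes.

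Several questions remain open. Theorem~\ref{T2} excludes the case in which exactly one limit measure has two points, which~\cite{CL} allows under its regularity assumptions. We obtain no rate of convergence, and we do not treat the orthogonal and symplectic classes. Theorem~\ref{T3} holds for every spectral measure, but Theorem~\ref{T4} concerns rank one only. For spectral measures of higher rank we expect the inner structure of the jumps to be visible in the tail. The mesoscopic statistics discussed in~\cite{KZ,KM} are also not addressed here.

\end{document}
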